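\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bp}{\mathbf p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\rel}{\mathsf r}
\newcommand{\rs}{r_{2^\infty}}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\last}{last}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Mat}{Mat}

\title{Goldfeld's average rank conjecture for the curves $y^2=x^3-dx$ with root number $-1$}
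\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We order the elliptic curves $E_d:y^2=x^3-dx$ by conductor and prove that those with root number $-1$ have average analytic rank exactly $1$. No Riemann Hypothesis for $L(s,E_d)$ and no conjecture on Gauss sums is assumed. The main step shows that a proportion $O((\log X)^{-7/6})$ of the curves of conductor at most $X$ have $2^\infty$-Selmer corank at least $3$. This saving exceeds the trivial bound $O(\log X)$ for the analytic rank, so no moment of $L$-functions is needed. We obtain it from a form of Smith's method in which any large prime factor of $d$ can be varied. The proof uses two recent theorems, the $2$-converse theorem and a zero-free half-plane for Dedekind zeta functions.
\end{abstract}

\maketitle

\section{Introduction}

For an elliptic curve $E$ over $\Q$, we write $r(E)$ for its analytic rank, $W(E)$ for its root number, $N(E)$ for its conductor and $\rs(E)$ for the corank of its $2^\infty$-Selmer group. Goldfeld \cite{Go} conjectured that the average analytic rank in a family of twists is as small as the root numbers allow. It should be $1$ over the curves with $W(E)=-1$, and $0$ over the others. This says more than that almost all twists have rank $0$ or $1$. The only general upper bound is $r(E)\ll\log N(E)$, so a set of density $1/\log N$ could change the average.

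For quadratic twists, Heath-Brown \cite{HB} bounded both averages by $\frac32$ under the Generalized Riemann Hypothesis (GRH). Smith \cite{Sm1,Sm2} proved that almost all twists have $\rs\le1$, and the $2$-converse theorem of \cite{OA1} transfers this to analytic ranks. The average was then determined in \cite{OA2}. There the twists of large rank are controlled by a second moment estimate adapted from Li \cite{Li}.

Much less is known for the quartic twists $E_d:y^2=x^3-dx$, which are the curves over $\Q$ with $j$-invariant $1728$. Kane and Thorne \cite{KT} studied their $2$-isogeny Selmer groups. Castillo, de Faveri and Dunn \cite{CDD} computed mollified moments when $d$ varies over $\Z[i]$, but no second moment bound of the expected size is known when $d$ varies over $\Z$. David, Devin, Fazzari and Waxman \cite{DDFW} ordered the odd fourth-power-free integers $d$ by size. Under GRH, they bounded the average analytic rank for each root number by $\frac{13}6$, and by $\frac32$ if a Patterson-type conjecture is also assumed. The recent preprint \cite{ERH} on the Riemann Hypothesis for Hecke characters of finite order does not remove their hypothesis, since the character attached to $E_d$ has infinite order. To our knowledge, neither average was known to be bounded without GRH, in any ordering of this family by size or by conductor.

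In this paper we order the curves by conductor and determine the average for root number $-1$.

\subsection{Statement of the main results}

Let $\cF$ be the set of non-zero fourth-power-free integers, and let
\[
\cF^-(X)=\{d\in\cF:\ N(E_d)\le X,\ W(E_d)=-1\}.
\]

\begin{theorem}\label{main}
As $X\to\infty$,
\[
\frac1{\#\cF^-(X)}\sum_{d\in\cF^-(X)}r(E_d)=1+O\big((\log X)^{-1/6}\big).
\]
The same holds when $d$ is restricted to odd integers.
\end{theorem}

Let $n(d)$ be the product of the odd primes dividing $d$, so that $n(d)^2\le N(E_d)\le2^8n(d)^2$. There are $\asymp D(\log D)^2$ elements of $\cF$ with $n(d)\le D$. Theorem~\ref{main} follows from the next estimate, which saves more than a full logarithm.

\begin{theorem}\label{selmer}
Let $\kappa=\log_2\frac74=0.807\ldots$. For every $\varepsilon>0$,
\[
\#\{d\in\cF:\ n(d)\le D,\ \rs(E_d)\ge3\}\ll_\varepsilon D(\log D)^{\kappa+\varepsilon}.
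\]
\end{theorem}

\begin{corollary}\label{cor}
For all $d\in\cF^-(X)$ outside a proportion $O((\log X)^{-7/6})$, the curve $E_d$ has analytic and Mordell--Weil rank $1$ and a finite Tate--Shafarevich group. The average Mordell--Weil rank over $\cF^-(X)$ is $1+O((\log X)^{-1/6})$.
\end{corollary}

Apart from classical results, we use the following two theorems. Both are at present available as preprints.

\begin{theorem}[{\cite[Theorem 1.1]{OA1}}]\label{converse}
Let $E/\Q$ be an elliptic curve with $\rs(E)\le1$. Then its analytic and Mordell--Weil ranks equal $\rs(E)$, and its Tate--Shafarevich group is finite.
\end{theorem}

For curves with complex multiplication by $\Z[i]$, see also Kriz \cite{Kr}.

\begin{theorem}[\cite{Liu,ERH}]\label{qrh}
There is an absolute constant $\theta<1$ such that no Dedekind zeta function has a zero with $\operatorname{Re}s>\theta$.
\end{theorem}

Any value of $\theta$ suffices for us. See \cite{FSW} for an account of the first such result, contributed by Cureton and Thorner after the work \cite{OA3}. The preprint \cite{ERH} gives $\theta=\frac12$.

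\begin{remark}
We do not determine the average for root number $+1$. That would require a saving of $\log D$ for corank $2$, which our method does not reach. We also need the ordering by conductor. In the ordering by $|d|$ used in \cite{DDFW}, the integers with a bounded number of prime factors are too numerous to discard, and our method gains nothing for them.
\end{remark}

\subsection{Sketch of proof of Theorem \ref{selmer}}

We bound $\rs(E_d)$ by the nullity of a $2$-adic matrix $A_d$. Its entries are power series in $\lambda=1+i$, whose coefficients are Milnor invariants of the primes dividing $d$. Give a prime weight $1$ if its exponent in $d$ is odd, and weight $2$ otherwise. When we vary a set of primes of total weight $k$, the first digit of $A_d$ that involves all of them is the $k$-th. We show that this digit is uncorrelated with the earlier ones. It follows that a kernel of dimension at least $3$ survives two more digits with probability at most about $\frac14$.

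The Cauchy--Schwarz inequality allows us to vary one prime in each range $2^j\le\log p<2^{j+1}$. Such a range contains no prime factor of $d$ with probability $\frac18$, and only factors of weight $1$ with probability $\frac38$. Each range therefore gains a factor
\[
\tfrac18+\tfrac38\cdot\tfrac12+\tfrac12\cdot\tfrac14=\tfrac7{16}<\tfrac12,
\]
and there are about $\log_2\log D$ ranges.

The idea of taking differences over a grid of primes, and applying the Chebotarev theorem to a last prime, is due to Smith \cite{Sm1}. He varies primes at which the Selmer classes under study behave trivially, and keeps the Legendre symbols fixed across the grid. We cannot afford either restriction. We remove the second by expanding in a free pro-$2$ group, where every digit is defined for every $d$. We remove the first by a reciprocity law, which moves the contribution of all the rows of $A_d$ onto a single Frobenius element.

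The description of Galois modules by Milnor invariants goes back to Koch \cite{Ko} and Morishita \cite{Mor}. Our reciprocity law is an approximate arithmetic form of Milnor's cyclic symmetry \cite{Mi}. A related reciprocity law was brought into Smith's method by Koymans and Pagano \cite{KP}. Our use of the Cauchy--Schwarz inequality follows Babai, Nisan and Szegedy \cite{BNS}.

\subsection{Structure of the paper}

Section~\ref{background} contains the background on primes and Galois groups. In Section~\ref{matrix} we construct $A_d$ and compute its digits. Section~\ref{proofs} states the key estimate, Proposition~\ref{key}, and deduces the main results from it. The reciprocity law is proved in Section~\ref{reciprocity}, and Proposition~\ref{key} in Section~\ref{cancellation}.

\section{Galois groups and Magnus expansions}\label{background}

Throughout, $D$ is sufficiently large, and
\[
L=\log\log D,\qquad H=\lceil\log D\rceil^2,\qquad j_0=\lceil\sqrt L\rceil.
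\]
Note that $2^{j_0}$ exceeds any fixed power of $L$, while $2^{j_0}=(\log D)^{o(1)}$. The symbols $\E$ and $\Prob$ refer to uniform measures unless we say otherwise.

\subsection{Primes in short intervals}

A prime $p$ is \emph{large} if $\log p\ge2^{j_0}$, and \emph{small} otherwise. For $j\ge j_0$, the $j$-th \emph{block} is the set of primes with $2^j\le\log p<2^{j+1}$. A \emph{short interval} is a set
\[
P=\{p:\ h\le H\log p<h+1\},\qquad h\in\Z,\quad 2^{j_0}H\le h\le H\log D,
\]
and its \emph{left endpoint} is $y=e^{h/H}$. Each short interval lies in one block, and $\log D=y^{o(1)}$.

\begin{lemma}\label{cheb}
There is an absolute constant $0<\eta\le\frac18$ with the following property. Let $P$ be a short interval with left endpoint $y$. Let $M/\Q$ be a Galois extension of degree at most $y^\eta$, ramified at no more than $300L$ primes, all at most $2D$ and none in $P$. Then $|P|\ge y^{1/2}$, and every class function $\varphi$ on $\operatorname{Gal}(M/\Q)$ with $|\varphi|\le1$ satisfies
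\[
\big|\E_{p\in P}\,\varphi(\Frob_p)-\E_g\,\varphi(g)\big|\le y^{-\eta}.
\]
\end{lemma}

\begin{proof}
Fix $\max(\theta,\frac12)<\theta'<1$, and let $n_M$ and $\Delta_M$ be the degree and absolute discriminant of $M$. By Theorem~\ref{qrh} and the explicit formula of \cite{LO} (see also \cite[Theorem 1.1]{FSW}), the number of $p\le x$ with Frobenius class $C$ is
\[
\frac{|C|}{n_M}\operatorname{li}(x)+O\big(x^{\theta'}(n_M+\log\Delta_M)\big).
\]
By \cite[Proposition 6]{Se}, $\log\Delta_M\le n_M(\log n_M+300L\log2D)$. The total error over all classes at the endpoints of $P$ is thus at most $y^{\theta'+2\eta+o(1)}$, while $\operatorname{li}(e^{1/H}y)-\operatorname{li}(y)=y^{1-o(1)}$. Take $\eta=(1-\theta')/4$.
\end{proof}

\subsection{Generators and relations}

Let $S$ consist of $\infty$ and the primes up to $2D$. Let $G$ be the Galois group of the maximal $2$-extension of $\Q$ unramified outside $S$. For $v\in S$, let $G_v$ be the maximal pro-$2$ quotient of the local Galois group, and fix a decomposition map $G_v\to G$. The maps at odd primes will be chosen in Lemma~\ref{random}.

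Each $G_v$ has a minimal presentation with $n_v$ generators $y_{v,i}$ and one relator $\rel_v$ \cite{Ko}. We have $n_2=3$. At infinity, the generator is a complex conjugation $\gamma_\infty$ and $\rel_\infty=\gamma_\infty^2$. At an odd prime $p$, the generators are a generator $\tau_p$ of inertia and a Frobenius element $\sigma_p$, and
\[
\rel_p=\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-p}.
\]
Fix $\gamma_2\in G$ that fixes $i$ and moves $\sqrt2$. By Kummer theory, $G$ is minimally generated by $\gamma_2$, $\gamma_\infty$ and the $\tau_p$. Let $F$ be the free pro-$2$ group on these \emph{free generators}, and write $G=F/\cR$. We lift the remaining local generators to $F$, so that each $\rel_v$ becomes an element of $\cR$.

\begin{lemma}\label{relations}
For any choice of lifts, $\cR$ is generated as a closed normal subgroup by the $\rel_v$ with $v\neq2$. Moreover, there are $\varrho,\varrho_g\in\cR$ such that
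\begin{equation}\label{product}
\prod_{v\in S}\rel_v=\varrho^2\prod_g\varrho_g\,g\,\varrho_g^{-1}g^{-1},
\end{equation}
where $g$ runs over the free generators. In both products we order the odd primes by size.
\end{lemma}

\begin{proof}
Transgression identifies the dual of $\cR/\cR^2[\cR,F]$ with $H^2(G,\F_2)$. The class attached to a character $\varphi$ has local invariant $\varphi(\rel_v)$ at $v$. Since $\Q$ has class number one and $2\in S$, the group $H^2(G,\F_2)$ injects into the Brauer group of $\Q$. So the invariants of a class determine it and have sum zero. This proves the first statement, and shows that $\prod_v\rel_v\in\cR^2[\cR,F]$.

Every element of this last group has the form on the right of \eqref{product}. By compactness, it is enough to check this in a finite quotient of $F$. Put $\cR_0=\cR$ and $\cR_{j+1}=[\cR_j,F]$. As $\cR_0/\cR_1$ is abelian, we can choose $\varrho$ so that the identity holds modulo $\cR_1$. The commutator map $\cR_j/\cR_{j+1}\times F\to\cR_{j+1}/\cR_{j+2}$ is bilinear and its image generates. Hence an error in $\cR_{j+1}$ can be moved into $\cR_{j+2}$ by multiplying the $\varrho_g$ by elements of $\cR_j$.
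\end{proof}

We apply the lemma with arbitrary lifts $\sigma'_p$ of the Frobenius elements, and write $\varrho_p=\varrho_{\tau_p}$. From now on, $\sigma_p$ denotes the lift
\begin{equation}\label{lift}
\sigma_p=\sigma_p'\varrho_p.
\end{equation}

\subsection{Magnus expansions}

For $y\in F$ and a word $\alpha$ in the free generators, let $\mu(y;\alpha)\in\Z_2$ be the coefficient of $\alpha$ in the Magnus expansion of $y$. This is the image of $y$ under the map $g\mapsto1+x_g$ into non-commuting power series. The numbers $\mu(\sigma_p;\alpha)$ are the \emph{Milnor invariants}. Let $\pi$ be a representation of $F$ for which the operators $N_g=\pi(g)-1$ generate a topologically nilpotent algebra, and let $f$ be a cocycle for $\pi$. Then
\begin{equation}\label{magnus}
\pi(y)=\sum_\alpha\mu(y;\alpha)N_\alpha,\qquad f(y)=\sum_{\alpha,\,g}\mu(y;\alpha g)N_\alpha f(g),
\end{equation}
where $N_\alpha$ is the product of the $N_g$ along $\alpha$.

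When primes $p_a$ are labelled by indices $a$, we abbreviate the letter $\tau_{p_a}$ to $a$. We write $\Ord(I)$ for the set of words that use each index of $I$ exactly once, and $\last(\alpha)$ for the last letter of $\alpha$.

\subsection{Simple functions}

Consider a product of $O(L)$ short intervals. We call a function on it \emph{simple} if its value is determined by $O(L^5)$ functions with values in $\{0,1\}$, each of which is independent of at least one coordinate. The implied constants are absolute. A function of boundedly many simple functions is simple.

Our main example is a sum of terms, each independent of at least one coordinate, in an abelian group of order $\exp(O(L^4))$. Such a sum is simple, as we see by grouping the terms according to the first coordinate they omit.

\section{Properties of the Selmer group of $E_d$}\label{matrix}

\subsection{Cells}

A \emph{cell} is a set of integers of the form
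\[
d=d_0\prod_{a\in J}p_a^{e_a},\qquad p_a\in P_a,\qquad J=\{0,1,\dots,t-1\}.
\]
Here $d_0\in\cF$ is fixed and has only small prime factors, the exponents $e_a\in\{1,2,3\}$ are fixed, and the $P_a$ are distinct short intervals, of which $P_0$ is the highest. We require $s+t\le100L$, where $s$ is the number of odd primes dividing $d_0$.

The \emph{weight} $\nu_a$ of an index is $1$ if $e_a$ is odd, and $2$ otherwise. Let $t_1$ be the number of indices of weight $1$. In each block that contains some $P_a$, choose one such index of largest weight. Let $J_1$ be the set of chosen indices, and let $K$ be its total weight. The numbers $s,t,t_1,K$ can be read off from any $d$ in the cell.

In this section we fix a cell with $t\ge2$. We put $J^*=J\setminus\{0\}$, and let $S_0$ consist of $\infty$ and the primes dividing $2d_0$.

\subsection{The map $A_d$}

Let $\cO=\Z_2[i]$, $V=\Q_2(i)$ and $\lambda=1+i$. By complex multiplication, the $2$-adic Tate module of $E_d$ is $\cO$, with a semilinear action $\rho_d=\kappa_d\rho_1$ of $G$. Here $\kappa_d:G\to\mu_4$ is a Kummer cocycle, which we may take to be multiplicative in $d$. For odd $p$ with $p^e\|d$, the operator $\rho_d(\tau_p)$ is multiplication by $(\pm i)^e$, with a sign that depends only on $p$.

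Each operator $N_g=\rho_d(g)-1$ maps $\lambda^j\cO$ into $\lambda^{j+1}\cO$, since the graded pieces of $\cO$ have order $2$. The operator $N_a=N_{\tau_{p_a}}$ is multiplication by an element of $\lambda$-adic valuation $\nu_a$.

Let $B$ consist of $\gamma_2$, $\gamma_\infty$ and the $\tau_p$ with $p$ odd and $p\mid d_0$. Define
\[
U=V^{J^*}\oplus V^B,\qquad U_j=(\lambda^j\cO)^{J^*}\oplus(\lambda^j\cO)^B.
\]
For $u=((z_a),(u_g))\in U$, put $z_0=0$. Let $f_u:F\to V$ be the cocycle for $\rho_d$ given by
\[
f_u(\tau_{p_a})=-N_az_a\quad(a\in J),\qquad f_u(g)=\lambda u_g\quad(g\in B),
\]
and vanishing on the other free generators.

For $v\in S_0$, let $Z_v\subseteq V^{n_v}$ be the space of vectors $(f(y_{v,i}))_i$, where $f$ is a cocycle of $G_v$ with values in $V$. Define
\[
Y=V^{J^*}\oplus\bigoplus_{v\in S_0}V^{n_v}/Z_v,
\]
and let $Y_j$ be the image in $Y$ of $(\lambda^j\cO)^{J^*}\oplus\bigoplus_v(\lambda^{j-1}\cO)^{n_v}$. We have $U_{j+2}=2U_j$ and $Y_{j+2}=2Y_j$. A $\Q_2$-linear map $U\to Y$ has \emph{order $k$} if it sends $U_j$ into $Y_{j+k}$ for every $j$. Finally, define a map $A_d:U\to Y$ of order $0$ by
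\begin{equation}\label{defA}
(A_du)_a=N_a\big(f_u(\sigma_{p_a})+(\rho_d(\sigma_{p_a})-1)z_a\big),\qquad (A_du)_v=(f_u(y_{v,i}))_i.
\end{equation}

The \emph{type} of $d$ is the list of values of $\kappa_d$ at $\gamma_2$ and at the $y_{v,i}$ with $v\in S_0$. It determines $Y$ and the operators $N_g$ for $g\in B$. It is a product of functions of one prime, with values in a group of order $\exp(O(L))$.

\begin{lemma}\label{kernel}
Over $\Q_2$, we have $\dim\ker A_d\ge\rs(E_d)$ and $\dim Y=\dim U-1$.
\end{lemma}

\begin{proof}
The rational Selmer group is a subspace of $H^1(\Q,V)$ of dimension $\rs(E_d)$, whose classes are unramified outside $2d\infty$. A cocycle $f$ in such a class defines an affine action $z\mapsto\rho_d(g)z+f(g)$ on $V$. This action has pro-$2$ image, so it factors through $G$.

The element $\tau_{p_a}$ has a unique fixed point $z_a$, and there is exactly one cocycle in the class with $z_0=0$. This cocycle is $f_u$ for some $u\in U$. The point $z_a$ is also the unique fixed point of $\tau_{p_a}^{p_a}$, so the relation $\rel_{p_a}$ shows that $\sigma_{p_a}$ fixes $z_a$. Hence $A_du=0$.

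For odd $p\in S_0$, the same argument shows that every cocycle of $G_p$ is a coboundary, so $\dim Z_p=2$. Also $Z_\infty=\ker(1+\rho_d(\gamma_\infty))$ has dimension $1$. The groups $H^0(\Q_2,V)$ and $H^2(\Q_2,V)$ vanish, so the local Euler characteristic formula gives $\dim H^1(\Q_2,V)=2$ and $\dim Z_2=4$. Therefore $\dim Y=2(t-1)+2s+3$, while $\dim U=2(t-1)+2s+4$.
\end{proof}

We identify each $\lambda^j\cO/\lambda^{j+1}\cO$ with $\F_2$. For $w\in U_j/U_{j+1}$, let $\bar w\in\F_2^{J^*}$ be the vector of its coordinates indexed by $J^*$, and put $\bar w_0=0$. For a character $\xi$ of $Y_j/Y_{j+1}$, define $\bar\xi\in\F_2^{J^*}$ in the same way.

\begin{lemma}\label{digit}
Let $I\subseteq J$ contain $0$ and at least one other index, and let $k$ be its total weight. Fix the primes $p_a$ with $a\notin I$. Then $A_d=A_d^\flat+A_d^\sharp$, where:
\begin{enumerate}
\item the type of $d$ and the class of $A_d^\flat$ modulo maps of order $k+1$ together form a simple function of $(p_a)_{a\in I}$;
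\item $A_d^\sharp$ has order $k$, and for $w\in U_j/U_{j+1}$ and any character $\xi$ of $Y_{j+k}/Y_{j+k+1}$,
\[
\xi(A_d^\sharp w)=\sum_{a\in I\setminus\{0\}}\ \sum_{\alpha\in\Ord(I\setminus\{a\})}\bar\xi_a\big(\bar w_a+\bar w_{\last(\alpha)}\big)\,\mu(\sigma_{p_a};\alpha)\quad\text{in }\F_2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Expand \eqref{defA} by \eqref{magnus}. We get
\[
(A_du)_a=\sum_{\alpha,\,g}\mu(\sigma_{p_a};\alpha g)\,N_aN_\alpha\big(f_u(g)+N_gz_a\big),
\]
and a similar expansion for $f_u(y_{v,i})$. Only letters in $B\cup J$ contribute. For $g=\tau_{p_b}$ the last factor is $N_b(z_a-z_b)$. For $g\in B$ and $u\in U_j$, it lies in $\lambda^{j+1}\cO$.

Call a term \emph{full} if each index of $I$ occurs in it, as the row index $a$ or as a letter of $\alpha g$. Let $A_d^\sharp$ be the sum of the full terms, and $A_d^\flat$ the sum of the others.

There are at most $16$ possible pairs $(\rho_d(\gamma_2),\rho_d(\gamma_\infty))$. If we substitute a fixed pair, each term that is not full becomes independent of some coordinate in $I$. Before we divide by the $Z_v$, the maps of order $0$ modulo those of order $k+1$ form a group of order $\exp(O(L^3))$. So each of these $16$ sums is simple. The type is also simple, and it selects the correct sum. This proves (1).

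Each occurrence of an index $b$ in a term raises the valuation by $\nu_b$, and each letter of $B$ raises it by at least $1$. A full term in a row $a\in J^*$ therefore has order $k$. It has order $k+1$ unless $a\in I$ and $\alpha g\in\Ord(I\setminus\{a\})$. A full term in a row $v\in S_0$ has order $k+1$, because of the shift in the definition of $Y_j$. This proves (2).
\end{proof}

\subsection{The sequence of pairings}

For $k\ge0$ and $j\in\Z$, let $\cW_k^j\subseteq U_j/U_{j+1}$ consist of the classes of those $u\in U_j$ with $A_du\in Y_{j+k}$. Let $\cV^j_k$ consist of the restrictions to $Y_j$ of those characters $\xi:Y\to\Q/\Z$ that vanish on $Y_{j+1}+A_dU_{j-k+1}$. These $\F_2$-vector spaces depend only on $j\bmod2$, on the type, and on $A_d$ modulo maps of order $k$.

The formula $\langle\xi,u\rangle_k=\xi(A_du)$ defines a pairing
\[
\langle\ ,\ \rangle_k:\cV_k^{j+k}\times\cW_k^j\to\F_2.
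\]
Its right kernel is given by $A_du\in Y_{j+k+1}+A_dU_{j+1}$, so it is $\cW^j_{k+1}$. Its left kernel is the annihilator of $Y_{j+k}\cap A_dU_j$, which is $\cV^{j+k}_{k+1}$.

Put $\delta_k=\dim\cW_k^0+\dim\cW_k^1$. Then $\delta_0=\dim U\ll L$, and $\delta_k-\delta_{k+1}$ is the sum of the ranks of the two pairings at level $k$. By Lemma~\ref{kernel},
\begin{equation}\label{dims}
\delta_k\ge\rs(E_d),\qquad\dim\cV_k^0+\dim\cV_k^1=\delta_k-1.
\end{equation}

We call $d$ \emph{regular} if, for each $j$, the maps $w\mapsto\bar w$ on $\cW_8^j$ and $\xi\mapsto\bar\xi$ on $\cV_8^j$ are injective. They are then injective at every level $k\ge8$.

\begin{lemma}\label{regular}
The proportion of the cell that is not regular is $O(2^{s-t})$.
\end{lemma}

\begin{proof}
We claim that if $d$ is not regular, then some square-free divisor $\beta\neq1$ of $2d_0$, of either sign, is a square modulo $p_a$ for all $a\in J^*$. By Lemma~\ref{cheb}, the probability of this is at most $2^{s+2}(\frac12+o(L^{-1}))^{t-1}\ll2^{s-t}$.

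Suppose first that $u\in U_j$ represents a non-zero $w\in\cW^j_8$ with $\bar w=0$. Then all $z_a$ lie in $\lambda^{j+1}\cO$. The cocycle $f_u$ takes values in $\lambda^{j+1}\cO$, and modulo $\lambda^{j+2}$ it is a non-trivial quadratic character unramified outside $S_0$. Let $\Q(\sqrt\beta)$ be its field. Since $(A_du)_a\in\lambda^{j+8}\cO$, we have $f_u(\sigma_{p_a})\in\lambda^{j+2}\cO$, which proves the claim in this case.

Suppose next that a character $\xi$ of $Y$ represents a non-zero element of $\cV^j_8$ with $\bar\xi=0$. It induces a non-trivial character of $\bigoplus_{v\in S_0}(\lambda^{j-1}\cO/\lambda^j\cO)^{n_v}$, given by coefficients $b_{v,i}\in\{0,1\}$. By local class field theory, the elements $g_v=\prod_iy_{v,i}^{b_{v,i}}$ define a non-trivial element of $\prod_{v\in S_0}\Q_v^\times/\Q_v^{\times2}$.

Let $\chi:G\to\F_2$ be a character unramified outside $S_0$ and the $p_a$ with $a\in J^*$. There is $u\in U_{j-3}$ with $f_u\equiv\lambda^{j-1}\chi\bmod\lambda^j$ and $z_a\in\lambda^{j-1-\nu_a}\cO$. For this $u$, all the $(A_du)_a$ lie in $\lambda^j\cO$, so
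\[
0=\xi(A_du)=\sum_{v\in S_0}\chi(g_v).
\]
The $S_0$-units modulo squares form a subspace of dimension $s+2$ in $\prod_{v\in S_0}\Q_v^\times/\Q_v^{\times2}$, which has dimension $2s+4$. By Hilbert reciprocity, this subspace is its own annihilator. Taking $\chi$ unramified outside $S_0$, we deduce that $(g_v)$ is the image of an $S_0$-unit $\beta$. Taking $\chi$ to be the character of $\Q(\sqrt{p_a})$, we get $(\frac\beta{p_a})=\prod_{v\in S_0}(p_a,\beta)_v=1$.
\end{proof}

\section{Proof of the main theorems}\label{proofs}

Let $I=\{0,1,\dots,m\}$, and let $c_{ab}\in\F_2$ be given for $a\in I\setminus\{0\}$ and $b\in I$, with $c_{aa}=0$. For a tuple $\bp=(p_a)_{a\in I}$ of distinct odd primes in $S$, define
\[
\Phi_c(\bp)=\sum_{a=1}^m\ \sum_{\alpha\in\Ord(I\setminus\{a\})}c_{a,\last(\alpha)}\,\mu(\sigma_{p_a};\alpha)\in\F_2.
\]

\begin{proposition}\label{key}
The decomposition maps can be chosen so that the following holds. Let $3\le m\le100L$, and let $P_1<\dots<P_m<P_0$ be short intervals whose left endpoints satisfy
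\begin{equation}\label{sizes}
\log y_a\ge2^{a+j_0-5}\qquad(1\le a\le m).
\end{equation}
Suppose that there are distinct $a,b,b'\in\{1,\dots,m\}$ with
\begin{equation}\label{nondeg}
(c_{ab}+c_{ba}+c_{b0})+(c_{ab'}+c_{b'a}+c_{b'0})=1.
\end{equation}
Then every simple function $h$ on $\prod_{a\in I}P_a$ with $|h|\le1$ satisfies
\[
\big|\E_{\bp}\,h(\bp)(-1)^{\Phi_c(\bp)}\big|\le e^{-L^7}.
\]
\end{proposition}

We prove this in Section~\ref{cancellation}. In the rest of this section, we assume it and deduce the results of the introduction.

\subsection{The estimate on a cell}

Put $R=\lceil L^{2/3}\rceil$ and $k_1=\lceil\sqrt L\rceil$. In the next three lemmas, we fix a cell with
\begin{equation}\label{goodcell}
t>2R,\qquad t_1\ge5,\qquad K\ge k_1.
\end{equation}
An \emph{atom of level $k$} is a class of elements of the cell having the same type and the same $A_d$ modulo maps of order $k$. For $k\le K$ there are $\exp(O(L^3))$ atoms. The spaces $\cV^j_k$ and $\cW^j_k$ are constant on each atom, and so is regularity when $k\ge8$.

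Let $\Omega$ be the linear map from $\bigoplus_{j=0,1}\cV_k^{j+k}\otimes\cW_k^j$ to alternating matrices indexed by $J^*$ that is given by
\[
\Omega(\xi\otimes w)_{ab}=\bar\xi_a\bar w_b+\bar\xi_b\bar w_a.
\]
We view the pairings at level $k$ as a linear form on the same direct sum.

\begin{lemma}\label{equi}
Let $8\le k\le K$, and let $\fa$ be an atom of level $k$. Let $\mathcal T$ be a subspace of this direct sum on which $\Omega$ is injective and takes values of rank at most $R$. For each linear form $\psi$ on $\mathcal T$,
\[
\Prob\big(d\in\fa\text{ and }\langle\ ,\ \rangle_k=\psi\text{ on }\mathcal T\big)\le2^{-\dim\mathcal T}\,\Prob(\fa)+e^{-L^7}.
\]
\end{lemma}

\begin{proof}
By orthogonality, it is enough to prove that
\begin{equation}\label{character}
\big|\E\,1_\fa(d)(-1)^{\sum_i\langle\xi_i,w_i\rangle_k}\big|\le e^{-L^7}
\end{equation}
for each non-zero tensor $\sum_i\xi_i\otimes w_i$ in $\mathcal T$. Let $\Omega$ denote its matrix. The alternating matrix with all off-diagonal entries equal to $1$ has rank at least $t-2>R$. So the off-diagonal entries of $\Omega$ are not all equal. By symmetry, there are distinct $a,b,b'\in J^*$ with $\Omega_{ab}+\Omega_{ab'}=1$.

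The set $I_0=\{0,a,b,b'\}$ has weight at most $8\le k$. Choose an index $a^*\notin I_0$ of weight $1$. The set $I_0\cup J_1\cup\{a^*\}$ has weight at least $K$, and every weight is $1$ or $2$. Hence there is a set $I$ of weight exactly $k$ with $I_0\subseteq I\subseteq I_0\cup J_1\cup\{a^*\}$. All but at most four indices of $I\setminus\{0\}$ belong to $J_1$, and so lie in distinct blocks. If we relabel $I\setminus\{0\}$ in increasing order, then \eqref{sizes} holds.

Fix the primes outside $I$ and apply Lemma~\ref{digit}. Membership of $\fa$ and the contribution of $A_d^\flat$ to the pairings are simple functions. The contribution of $A_d^\sharp$ is $\Phi_c$, where
\[
c_{xy}=\sum_i\bar\xi_{i,x}(\bar w_{i,x}+\bar w_{i,y}).
\]
Since $\bar w_{i,0}=0$, we have $c_{ab}+c_{ba}+c_{b0}=\Omega_{ab}+\sum_i\bar\xi_{i,a}\bar w_{i,a}$, and likewise for $b'$. Thus \eqref{nondeg} holds, and Proposition~\ref{key} gives \eqref{character}.
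\end{proof}

\begin{lemma}\label{large}
We have $\Prob(d\text{ is regular and }\delta_{k_1}\ge R)\ll2^{-t}$.
\end{lemma}

\begin{proof}
Put $n=\lfloor R/5\rfloor$. If $\delta_{k_1}\ge R$, then by \eqref{dims} there are $j,j'$ such that $\cW^j_k$ and $\cV_k^{j'}$ have dimension at least $2n$ for all $k\le k_1$. These two spaces are paired whenever $k\equiv j'-j\bmod2$. The ranks of all the pairings have sum $O(L)$, while $nk_1\gg L^{7/6}$. So at some level $8\le k<k_1$, their pairing has rank at most $n/4$.

Consider a regular atom of level $k$ on which $\cV_k^{j+k}$ and $\cW_k^j$ have dimension at least $2n$. Choose subspaces $\cV'$ and $\cW'$ of dimension $n$ whose images in $\F_2^{J^*}$ intersect trivially. Then Lemma~\ref{equi} applies to $\cV'\otimes\cW'$. There are at most $2^{n^2/2}$ matrices of size $n\times n$ and rank at most $n/4$. Summing over atoms, $j$ and $k$, we bound the probability by $2k_1(2^{-n^2/2}+e^{-L^6})$. This is $O(2^{-t})$, since $t\le100L$.
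\end{proof}

\begin{lemma}\label{two}
Let $8\le k<K$, and let $\fa$ be a regular atom of level $k$ with $\delta_k\ge3$. Then
\[
\Prob(d\in\fa\text{ and }\delta_{k+2}=\delta_k)\le\tfrac14\Prob(\fa)+e^{-L^6}.
\]
\end{lemma}

\begin{proof}
If $\delta_{k+2}=\delta_k$, then the pairings at levels $k$ and $k+1$ vanish, and the spaces at these two levels are the same. Each of the four products $\cV^{j'}\times\cW^j$ is paired at exactly one of these levels. By \eqref{dims}, some $\cW^j$ has dimension at least $2$, and $\dim\cV^0+\dim\cV^1\ge2$. By regularity, $\Omega(\xi\otimes w)\ne0$ whenever $\xi$ and $w$ are non-zero and $\bar\xi\neq\bar w$. There are three cases.
\begin{enumerate}
\item Both $\cV^0$ and $\cV^1$ are non-zero. Pairing them with $\cW^j$, we find a pure tensor with $\Omega\neq0$ at each of the two levels.
\item Some $\cV^{j'}$ has dimension at least $2$, and both $\cW^0$ and $\cW^1$ are non-zero. Again we find such a tensor at each level.
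\item Some $\cV^{j'}$ has dimension at least $2$, and $\dim\cW^j\ge3$. Choose $\xi\in\cV^{j'}$ and $w,w'\in\cW^j$ with $\bar\xi,\bar w,\bar w'$ independent. At one of the two levels, $\Omega$ is injective on the span of $\xi\otimes w$ and $\xi\otimes w'$.
\end{enumerate}
Apply Lemma~\ref{equi} to $\fa$, and to the atoms of level $k+1$ in $\fa$ with $\delta_{k+1}=\delta_k$. In each case we gain a factor $\frac14$ in total.
\end{proof}

\begin{proposition}\label{cell}
On every cell,
\[
\Prob\big(\rs(E_d)\ge3\big)\ll e^{L^{3/4}}\big(2^{-K}+2^{s-t}+4^{-t_1}\big).
\]
\end{proposition}

\begin{proof}
The bound is trivial unless \eqref{goodcell} holds. By Lemmas~\ref{regular} and~\ref{large}, we may restrict to regular $d$ with $\delta_{k_1}<R$. If $\rs(E_d)\ge3$, then $\delta_k\ge3$ for all $k$.

Consider the levels $k=k_1,k_1+2,\dots$ below $K$. There are at least $(K-k_1)/2$ of them, and $\delta_{k+2}<\delta_k$ at fewer than $R$ of them. There are at most $(K+1)^R$ possibilities for this exceptional set of levels. Fix one, and apply Lemma~\ref{two} successively at the other levels. The probability is then at most
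\[
(K+1)^R\big(4^{R-(K-k_1)/2}+e^{-L^5}\big)\ll e^{L^{3/4}}2^{-K}.\qedhere
\]
\end{proof}

\subsection{Summing over the cells}

\begin{proof}[Proof of Theorem \ref{selmer}]
Each odd square-free $n$ equals $n(d)$ for exactly $8\cdot3^{\omega(n)}$ elements $d\in\cF$. The number of $d$ with $n(d)\le D$ and more than $100L$ odd prime factors is $\ll2^{-100L}\sum_{n\le D}6^{\omega(n)}\ll D$. The number with two prime factors $p,p'$ in one short interval is
\[
\ll D(\log D)^2\sum_{p,p'}\frac1{pp'}\ll D(\log D)^2\,\frac LH\ll DL.
\]
The remaining $d$ lie in disjoint cells, on which $n(d)\le e^{100L/H}D\le2D$.

By Proposition~\ref{cell}, it is enough to bound $\sum_{n\le2D}h(n)$. Here $h(n)$ is the sum over $n(d)=n$ of one of the three functions $2^{-K}$, $2^{s-t}$, $4^{-t_1}$, whose definitions extend to all $d$. In each case $h(np)\le6h(n)$ for $p\nmid2n$. Writing $\log x=\log(x/n)+\sum_{p\mid n}\log p$ and using Chebyshev's bound, we get
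\[
\sum_{n\le x}h(n)\ll\frac x{\log x}\sum_{n\le x}\frac{h(n)}n.
\]

Take $x=2D$, and extend the last sum to all odd square-free $n$ composed of small primes and primes from the blocks with $j\le\log_2\log2D$. The sum then factors. The small primes contribute $\ll2^{6j_0}=(\log D)^{o(1)}$. For $0\le z\le3$, Mertens' theorem gives $\prod(1+z/p)=2^z+O(2^{-j})$, where $p$ runs over the $j$-th block.

For the function $2^{-K}$, we separate the $d$ with no prime factor in the block, with only factors of weight $1$, and with some factor of weight $2$. The block contributes
\[
1+\tfrac12(4-1)+\tfrac14(8-4)+O(2^{-j})=\tfrac72+O(2^{-j}).
\]
For the other two functions it contributes $2^{3/2}+O(2^{-j})$, which is smaller. Hence
\[
\sum_{n\le2D}h(n)\ll D(\log D)^{\log_2(7/2)-1+o(1)}=D(\log D)^{\kappa+o(1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
For odd $d\in\cF$, the root number $W(E_d)$ is $(-1)^{(n(d)-1)/2}$ times a function of $d\bmod16$ \cite[Lemma 3.1]{DDFW}. So $W(E_{49d})=-W(E_d)$ when $(d,14)=1$. The number of odd elements of $\cF^-(X)$ is therefore at least
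\[
\sum_{\substack{n\le\sqrt X/112\\ n\text{ square-free},\ (n,14)=1}}3^{\omega(n)}\gg\sqrt X(\log X)^2.
\]

By Monsky's theorem \cite{Mon}, $\rs(E_d)$ is odd for $d\in\cF^-(X)$. By Theorem~\ref{selmer} and the inequality $\kappa<\frac56$, it equals $1$ with $O(\sqrt X(\log X)^{5/6})$ exceptions. Theorem~\ref{converse} applies to all the other curves. An exceptional curve has analytic rank $O(\log X)$ by \cite[Proposition 5.7]{IK}, and Mordell--Weil rank $O(\log X)$ by descent via a $2$-isogeny. The exceptions thus contribute $O((\log X)^{-1/6})$ to either average.
\end{proof}

\section{Reciprocity for Milnor invariants}\label{reciprocity}

We keep the notation of Proposition~\ref{key}. The function $\Phi_c$ involves the Frobenius elements at $p_1,\dots,p_m$. In this section we replace it by a function of $\sigma_{p_0}$.

Consider row vectors over $\F_2$ with basis $\mathsf s,[0],\dots,[m],\mathsf f$. Define a matrix $M_0$ by $\mathsf sM_0=[0]$, with $M_0$ killing the other basis vectors. For $1\le a\le m$, define $M_a$ by
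\[
\mathsf sM_a=\mathsf s,\qquad[b]M_a=[a]+c_{ab}\,\mathsf f,\qquad\mathsf fM_a=\mathsf f.
\]
Let $\ell(M)$ be the $\mathsf f$-coordinate of $\mathsf sM$. For $\alpha\in\Ord(I)$, the number $\ell(M_\alpha)$ is the sum of $c_{ab}$ over the pairs of consecutive letters $b,a$ of $\alpha$ in which $a$ comes after the letter $0$. Hence, for $\alpha\in\Ord(I\setminus\{a\})$,
\begin{equation}\label{rotate}
\ell(M_\alpha M_a+M_aM_\alpha)=\begin{cases}c_{a,\last(\alpha)}&\text{if }a\ne0,\\ \ell(M_0M_\alpha)&\text{if }a=0.\end{cases}
\end{equation}
Define
\[
\Psi(\bp)=\sum_{\alpha\in\Ord(I\setminus\{0\})}\ell(M_0M_\alpha)\,\mu(\sigma_{p_0};\alpha)\in\F_2.
\]

\begin{proposition}\label{recip}
The function $\Phi_c+\Psi$ on $\prod_{a\in I}P_a$ is simple.
\end{proposition}

\begin{proof}
Define a homomorphism
\begin{equation}\label{defpi}
\pi_\bp:F\to1+T\Mat_{m+3}\big(\F_2[T]/(T^{m+2})\big)
\end{equation}
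by sending $\tau_{p_a}$ to $1+TM_a$ for $a\in I$, and the other free generators to $1$. The elements congruent to $1$ modulo $T^{m+1}$ form a central subgroup of exponent $2$.

Let $\mathcal D(\bp)$ consist of the following data:
\begin{enumerate}
\item $\pi_\bp(y)$ modulo $T^{m+1}$, for $y=\varrho,y_{2,1},y_{2,2},y_{2,3}$;
\item $\pi_\bp(\sigma'_{p_a})$ and $\pi_\bp(\varrho_{p_a})$ modulo $T^m$, for $a\in I$;
\item $(1+TM_a)^{-p_a}$, for $a\in I$.
\end{enumerate}
These data lie in a group of order $\exp(O(L^4))$. In the expansions \eqref{magnus} of (1) and (2), each term depends on at most $m$ of the $m+1$ primes. So $\mathcal D$ is simple.

We apply $\pi_\bp$ to \eqref{product}. The factors belonging to $\gamma_2$, to $\gamma_\infty$, to $v=\infty$ and to odd primes outside $\bp$ map to $1$. The remaining factors occur in an order that does not depend on $\bp$. The images of $\varrho^2$ and $\rel_2$ are determined by (1), because $\rel_2$ lies in the Frattini subgroup of the free group on the $y_{2,i}$.

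For $y\in F$, let $y^\flat$ be the part of $\pi_\bp(y)$ of degree less than $m$, and let $C(y)$ be the coefficient of $T^m$. Then
\[
\pi_\bp(y)(1+TM_a)\pi_\bp(y)^{-1}=y^\flat(1+TM_a)(y^\flat)^{-1}\big(1+T^{m+1}[C(y),M_a]\big).
\]
We use this with $y=\sigma'_{p_a}$ on the left of \eqref{product}, and with $y=\varrho_{p_a}$ on the right. Collecting the central factors, we find that $\sum_a[C(\sigma'_{p_a})+C(\varrho_{p_a}),M_a]$ is determined by $\mathcal D$. By \eqref{lift}, the matrices $C(\sigma_{p_a})$ and $C(\sigma'_{p_a})+C(\varrho_{p_a})$ differ by a function of $\mathcal D$. Therefore
\[
\sum_{a\in I}\ell\big([C(\sigma_{p_a}),M_a]\big)=\sum_{a\in I}\ \sum_{|\alpha|=m}\mu(\sigma_{p_a};\alpha)\,\ell(M_\alpha M_a+M_aM_\alpha)
\]
is simple, where $\alpha$ runs over the words of length $m$ in $I$. A term with $\alpha\notin\Ord(I\setminus\{a\})$ is independent of some $p_b$, so the sum of these terms is simple. By \eqref{rotate}, the other terms have sum $\Phi_c+\Psi$.
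\end{proof}

The next lemma will show that the differences of $\Psi$ do not vanish identically.

\begin{lemma}\label{bracket}
Let $a_1,\dots,a_m$ be an ordering of $\{1,\dots,m\}$ with $a_1=a$, $a_{m-1}=b$ and $a_m=b'$. Let $Q=[M_{a_1},[M_{a_2},\dots,[M_b,M_{b'}]\dots]]$. Then $\ell(M_0Q)$ equals the left side of \eqref{nondeg}.
\end{lemma}

\begin{proof}
We claim that each successive bracket $Q'$ satisfies
\[
\mathsf fQ'=0,\qquad[x]Q'=[b]+[b']+(\gamma+c_{bx}+c_{b'x})\,\mathsf f\quad(x\in I),
\]
for a constant $\gamma\in\F_2$. For $Q'=[M_b,M_{b'}]$ this holds with $\gamma=c_{bb'}+c_{b'b}$. If it holds for $Q'$, then for $1\le e\le m$,
\begin{align*}
[x]M_eQ'&=[b]+[b']+(\gamma+c_{be}+c_{b'e})\,\mathsf f,\\
[x]Q'M_e&=(c_{eb}+c_{eb'}+\gamma+c_{bx}+c_{b'x})\,\mathsf f.
\end{align*}
So it holds for $[M_e,Q']$, with constant $c_{eb}+c_{be}+c_{eb'}+c_{b'e}$. Now take $e=a$ and $x=0$.
\end{proof}

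\section{Cancellation over the primes}\label{cancellation}

\subsection{Representations attached to boxes}

A \emph{box} is a choice of two distinct primes $p_a,p'_a\in P_a$ for each $1\le a\le m$. Its $2^m$ \emph{vertices} are obtained by selecting one prime from each pair. Let $\mathcal E=\F_2[\epsilon_1,\dots,\epsilon_m]/(\epsilon_1^2,\dots,\epsilon_m^2)$. Define
\[
\hat\pi:F\to\operatorname{GL}_{m+3}(\mathcal E)
\]
by sending $\tau_{p_a}$ and $\tau_{p_a'}$ to $1+\epsilon_aM_a$, and the other free generators to $1$. Let $\phi(g)$ be the coefficient of $\epsilon_1\cdots\epsilon_m$ in $\ell(M_0\hat\pi(g))$. By \eqref{magnus},
\begin{equation}\label{boxsum}
\sum_{\text{vertices }\mathbf x}\Psi(p_0,\mathbf x)=\phi(\sigma_{p_0}).
\end{equation}

For $\mathbf x=(x_1,\dots,x_m)\in P_1\times\dots\times P_m$, define $\pi_{\mathbf x}$ as in \eqref{defpi}, but with only $\tau_{x_1},\dots,\tau_{x_m}$ acting non-trivially. Put $\Theta(\mathbf x)=(\pi_{\mathbf x}(\sigma_{x_a}))_{1\le a\le m}$. This function takes $\exp(O(L^4))$ values.

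\begin{lemma}\label{descent}
If $\Theta$ is constant on the vertices of a box, then $\hat\pi$ factors through $G$.
\end{lemma}

\begin{proof}
Let $I'\subseteq\{1,\dots,m\}$ be non-empty, and consider a face of the box on which exactly the coordinates in $I'$ vary. For $g\in F$, the coefficient of $\prod_{b\in I'}\epsilon_b$ in $\hat\pi(g)$ equals the coefficient of $T^{|I'|}$ in the sum of $\pi_{\mathbf x}(g)$ over that face. Indeed, by \eqref{magnus}, the words of length $|I'|$ that omit an index of $I'$ cancel in pairs.

Let $p\in\{p_a,p_a'\}$ and $a\notin I'$. Take $g=\sigma_p$ and a face with $x_a=p$. The sum over the face is zero, because $\Theta$ is constant. Hence $\hat\pi(\sigma_p)\equiv1\bmod\epsilon_a$, and $\hat\pi(\sigma_p)$ commutes with $\hat\pi(\tau_p)=1+\epsilon_aM_a$. This element has square $1$ and $p$ is odd, so $\hat\pi(\rel_p)=1$. The relators at $\infty$ and at the other odd primes clearly map to $1$. We conclude by Lemma~\ref{relations}.
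\end{proof}

The function $\phi$ need not be a class function. We deal with this by choosing the decomposition maps at random.

\begin{lemma}\label{random}
The decomposition maps can be chosen so that the following holds for all $m$, $c$ and $P_0,\dots,P_m$ as in Proposition~\ref{key}. For every box such that $\hat\pi$ factors through $G$,
\[
\big|\E_{q\in P_0}(-1)^{\phi(\sigma_q)}\big|\le2y_0^{-\eta},
\]
where $y_0$ is the left endpoint of $P_0$.
\end{lemma}

\begin{proof}
Start with any decomposition maps. Conjugate those at the odd primes by independent Haar-random elements of $G$.

Fix $m$, $c$, the box and $P_0$, and condition on the choices at the primes outside $P_0$. A homomorphism on $G$ kills $\tau_q$ if and only if it kills the conjugates of $\tau_q$. So the choices at $q\in P_0$ affect neither the existence of $\hat\pi$ on $G$ nor its values. Suppose that it exists, and let $\mathcal G$ be its image.

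The signs $(-1)^{\phi(\sigma_q)}$ for $q\in P_0$ are independent random variables. Their means are $\varphi(\Frob_q)$, where $\varphi$ is the average of $(-1)^\phi$ over conjugacy classes of $\mathcal G$. By Hoeffding's inequality and $|P_0|\ge y_0^{1/2}$, we have
\[
\big|\E_q(-1)^{\phi(\sigma_q)}-\E_q\,\varphi(\Frob_q)\big|\le y_0^{-1/8}
\]
outside an event of probability at most $2\exp(-y_0^{1/4}/2)$. There are $\exp(O(L\log D))$ choices of $m$, $c$, the box and $P_0$, and $\log D=y_0^{o(1)}$. Hence one choice of decomposition maps works for all of them.

The field cut out by $\hat\pi$ is ramified at no more than $2m+1$ primes, none of which lies in $P_0$. By \eqref{sizes}, its degree satisfies $|\mathcal G|\le2^{(m+3)^22^m}\le y_0^\eta$. By Lemma~\ref{cheb}, it remains to show that $(-1)^\phi$ has mean zero on $\mathcal G$.

Let $z$ be the iterated commutator of $\tau_{p_{a_1}},\dots,\tau_{p_{a_m}}$, nested as in Lemma~\ref{bracket}. Then $\hat\pi(z)=1+\epsilon_1\cdots\epsilon_mQ$. By that lemma and \eqref{nondeg}, we have $\phi(gz)=\phi(g)+1$ for all $g$. So the mean is zero.
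\end{proof}

\subsection{Proof of Proposition \ref{key}}

Choose the decomposition maps as in Lemma~\ref{random}, and then choose the lifts \eqref{lift}. By Proposition~\ref{recip}, we have $h(-1)^{\Phi_c}=h'(-1)^\Psi$, where $h'$ is simple and $|h'|\le1$.

Partition $\prod_aP_a$ according to the value of $\Theta$ and the values of the functions that determine $h'$. This gives $\exp(O(L^5))$ sets, on each of which $h'$ is constant. Each set has the form $C_0\cap\dots\cap C_m$, where membership of $C_a$ is independent of the coordinate $a$, and $\Theta$ is constant on $C_0$. Fix one of these sets.

For $0\le j\le m$, let $\Gamma_j$ be the mean of
\[
\prod_{\bp}1_{C_0\cap C_{j+1}\cap\dots\cap C_m}(\bp)\,(-1)^{\Psi(\bp)}\cdot\prod_{a=1}^j1_{p_a\ne p'_a}.
\]
The mean is over pairs $p_a,p_a'\in P_a$ for $1\le a\le j$, and single primes in the other coordinates. The first product is over the $2^j$ resulting points $\bp$. We need to bound $\Gamma_0$.

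In $\Gamma_{j-1}$, the factors $1_{C_j}$ do not depend on $p_j$. Apply the Cauchy--Schwarz inequality in all the other variables, which removes these factors, and separate the terms with $p_j=p'_j$. We obtain
\[
|\Gamma_{j-1}|^2\le|\Gamma_j|+|P_j|^{-1}\qquad(1\le j\le m).
\]
A box contributes to $\Gamma_m$ only if all its vertices lie in $C_0$. This condition is independent of $p_0$, and it makes $\Theta$ constant on the vertices. By \eqref{boxsum} and Lemmas~\ref{descent} and~\ref{random}, we get $|\Gamma_m|\le2y_0^{-\eta}$. Using \eqref{sizes} and $|P_j|\ge y_j^{1/2}$, we conclude that
\[
|\Gamma_0|\le(2y_0^{-\eta})^{2^{-m}}+\sum_{j=1}^m|P_j|^{-2^{-j}}\le(m+2)\exp\big(-\eta\,2^{j_0-6}\big).
\]
Since $2^{j_0}$ exceeds any fixed power of $L$, the sum of these bounds over the $\exp(O(L^5))$ sets is at most $e^{-L^7}$. This proves Proposition~\ref{key}, and with it the results of the introduction. \qed

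\end{document}
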